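\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathscr{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title[Torsion in the cohomology of $\SL_3(\Z)$]
{Adiabatic limit, modular symbols\\ and torsion in the cohomology of $\SL_3(\Z)$}
\author{Claude}
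\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an invariant lattice in an irreducible representation of $\SL_3$ which is not
self-dual. We determine, in every degree, the exact exponential growth rate of the torsion in
$H^\bullet(\Lambda,L)$ as $\Lambda$ runs through all subgroups of finite index in $\SL_3(\Z)$.
The rate is the $L^2$-torsion in degree $3$ and zero otherwise. This proves the non-cocompact
form of the Bergeron--Venkatesh conjecture for $\SL_3(\Z)$ and these coefficients. The proof
deforms the Riemannian metric and the metric of the flat bundle along a long neck, and bounds
the regulators of Eisenstein cohomology with modular symbols of polynomial height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be an arithmetic lattice in a semisimple Lie group $G$, with symmetric space
$S=G/K$, and let $L$ be a $\Gamma$-invariant lattice in an algebraic representation of $G$.
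For $\Lambda\subseteq\Gamma$ of finite index the groups $H^q(\Lambda,L)$ are finitely
generated, and one may ask how their torsion grows with the index.

For cocompact $\Gamma$ and a tower of congruence subgroups with trivial intersection, Bergeron
and Venkatesh \cite[Conj.~1.3]{bv} conjectured that
$\log|H^q(\Lambda,L)_\tors|/[\Gamma:\Lambda]$ converges. The limit should vanish unless
$\mathrm{rk}\,G-\mathrm{rk}\,K=1$ and $q=(\dim S+1)/2$, in which case it should be given by the
$L^2$-torsion. For strongly acyclic $L$ they obtained the limit of the alternating sum over $q$,
using M\"uller's theorem \cite{mu}. For cocompact lattices in $\SL_3(\R)$, their limit formula
in a single degree is conditional on the congruence subgroup property. Ash, Gunnells, McConnell
and Yasaki \cite[\S 7]{agmy}, guided by computations which include $\mathrm{GL}_3(\Z)$,
extended the conjecture to non-cocompact groups and to families which are not towers.

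Two difficulties appear when there are cusps. The Cheeger--M\"uller theorem no longer applies.
Moreover, even a strongly acyclic $L$ has Eisenstein cohomology, whose regulators could absorb
the expected torsion. In $\Q$-rank one, growth of torsion has been studied by Pfaff \cite{pf},
M\"uller and Rochon \cite{mr1,mr2} and Berland \cite{ber}, among others. For principal
congruence subgroups of $\SL_m(\Z)$, Matz and M\"uller \cite{mm} proved that a regularized
analytic torsion approximates the $L^2$-torsion; their theorem does not relate this invariant to
integral cohomology. With trivial coefficients, Ab\'ert, Gelander and Nikolov \cite{agn} and
Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{abfg} proved that torsion grows
subexponentially in low degrees.

The aim of this paper is to prove the conjectured limit formula for $\SL_3(\Z)$, in each degree
separately, for all subgroups of finite index and all irreducible coefficients which are not
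self-dual. We now state the results precisely.

\medskip
\noindent\textbf{Limit formula.}
From now on $\Gamma=\SL_3(\Z)$, $G=\SL_3(\R)$ and $S=G/\mathrm{SO}(3)$. Let $V$ be the
irreducible representation of $\SL_3$ over $\Q$ with highest weight $a\varpi_1+b\varpi_2$. We
assume that
\[
a\neq b ,
\]
which means that $V$ is not self-dual. Let $L\subseteq V$ be a $\Gamma$-invariant lattice, for
instance $L=\Z^3$. Let $t^{(2)}(V)$ be the $L^2$-torsion of $S$ per unit volume (see
\eqref{eq-l2}). It is positive, and it is computed in \cite[\S 5]{bv}. Put
$\tau_V=\vol(\Gamma\backslash S)\,t^{(2)}(V)$.

\begin{thm}\label{thm-main}
For every $q\geqslant0$, as $\Lambda$ runs through the subgroups of finite index in $\Gamma$,
\[
\lim_{[\Gamma:\Lambda]\to\infty}\frac{\log|H^q(\Lambda,L)_\tors|}{[\Gamma:\Lambda]}
=\begin{cases}\tau_V&\text{if } q=3,\\ 0&\text{if } q\neq3.\end{cases}
\]
\end{thm}

For the principal congruence subgroup $\Gamma_N$ of level $N$ we also obtain an error term.

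\begin{thm}\label{thm-principal}
There is $c>0$ such that, as $N\to\infty$,
\[
\log|H^3(\Gamma_N,L)_\tors|=[\Gamma:\Gamma_N]\big(\tau_V+O(N^{-c})\big).
\]
\end{thm}

In homology, the same statements hold with $H_2$ in place of $H^3$. The self-dual case $a=b$,
which includes trivial coefficients, is not treated here: the spectral gap used below is then
absent.

\medskip
\noindent\textbf{A deformation along a neck.}
The analytic strategy resembles that of the proof by Puchol, Zhang and Zhu \cite{pzz} of the gluing
formula for analytic torsion forms. They stretch a collar of a hypersurface and, simultaneously,
multiply the metric of the flat bundle by an exponential weight. This Witten type weight opens a
spectral gap. Finite propagation speed then handles the large eigenvalues, and the small ones are
compared with a finite dimensional complex of Mayer--Vietoris type.

We work with the double of $\Gamma_N\backslash S$ truncated at depth $R$. Increasing
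$R$ lengthens the neck. The weight need not be inserted by hand, because along the neck the
canonical metric of the flat bundle is multiplied by an exponential on each weight space of $V$.
The integral cohomology does not depend on $R$, so we are free to take $R=\kappa\log N$ with
$\kappa$ small. Exhaustions were also used by L\"uck and Schick \cite{ls} to compute the
$L^2$-torsion of hyperbolic manifolds of finite volume.

\medskip
\noindent\textbf{Small eigenvalues.}
In contrast with \cite{pzz}, the number of small eigenvalues is unbounded here. We compare them
with those of a complex of integer matrices, of rank much smaller than the index, built from the
Mayer--Vietoris decomposition of the Borel--Serre boundary. Integrality then bounds their product
from below. The reduction of the rank is a linear algebra version of the rebuilding method of
\cite{abfg}.

\medskip
\noindent\textbf{Regulators.}
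The main new point is an upper bound for the regulator of $H^2(\Lambda,L)$. Following the
principle of Bergeron, \c{S}eng\"un and Venkatesh \cite{bsv}, we look for generators of low
complexity. We use the generalized modular symbols of Ash and Borel \cite{ab} attached to
$\mathrm{GL}_2\subseteq\SL_3$, and we prove that those of height at most $N^C$ span
$H^2(\Gamma_N,V)$ (Theorem \ref{thm-span}). Their periods at the cusps are Dirichlet series of
cusp forms of weight $a+b+3$. Since $a\neq b$, these series converge absolutely, and they can be
inverted with the M\"obius function. The form of our cycles is suggested by the theta lifts of
\cite{bcg,fm}, but no result of these papers is needed.

\medskip
Section \ref{s-prel} collects preliminaries, and \S\ref{s-model} builds the finite dimensional
model. In \S\ref{s-main} we construct the deformation and deduce Theorems \ref{thm-main} and
\ref{thm-principal} from three intermediate results. These are proved in \S\ref{s-small}
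(small eigenvalues), \S\ref{s-reg} (regulators) and \S\ref{s-an} (analytic torsion).

\medskip
\noindent\textbf{Notations.}
The automorphism $g\mapsto{}^tg^{-1}$ exchanges $a$ and $b$, so \textbf{we assume that $a>b$}.
We always write $n=[\Gamma:\Lambda]$. The letters $C,c$ denote positive constants which may
change from line to line. They depend only on $L$ and on choices made once and for all. The symbol
$o(n)$ is uniform in $\Lambda$. The standard basis of $\Z^3$ is $(e_i)$, its dual basis is
$(e_i^*)$, and $G$ acts on covectors by $g\xi=\xi\circ g^{-1}$. We put
$E_{ij}=1+e_i\otimes e_j^*$, $u=E_{13}$, $\mathbf e(z)=e^{2\pi iz}$ and $\log^+=\max(\log,0)$.

\section{Preliminaries}\label{s-prel}

We gather linear algebra in \S\ref{ss-lin}, fixed point estimates in \S\ref{ss-sub}, and the
results quoted on $S$ and on analytic torsion in \S\ref{ss-sym}.

\subsection{Complexes of lattices and some estimates}\label{ss-lin}

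Let $(E^\bullet,d)$ be a bounded complex of Euclidean lattices. We give $H^q(E\otimes\R)$ the
quotient norm, and we denote by $\Reg^q(E)$ the covolume of the image of $H^q(E)$ in it. Let
$\det'$ be the product of the nonzero singular values. The computation of
\cite[\S\S 2.1--2.2]{bv} gives
\begin{equation}\label{eq-rt}
\sum_q(-1)^q\log\frac{\Reg^q(E)}{|H^q(E)_\tors|}
=\sum_q(-1)^q\big(\log{\det}'d^q+\log\covol E^q\big).
\end{equation}

Let $d$ be a closed operator between Hilbert spaces with closed image. For $\alpha\in\im d$, let
$d^{-1}\alpha$ be the preimage of least norm. Suppose that $d^{-1}$ is compact, and let
$\sigma_1\leqslant\sigma_2\leqslant\cdots$ be the nonzero singular values of $d$, with
$\sigma_j=\infty$ if $j$ exceeds the rank. Put
\[
\EE(d,\e)=\sum_j\log^+(\e/\sigma_j).
\]
For a complex, $d$ stands for the direct sum of the differentials.

\begin{lem}\label{lem-compare}
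Let $d,d'$ be two such operators, let $A\geqslant1$, and let $r:\im d\to\im d'$ be a linear map
of norm at most $A$ such that
$\|d^{-1}\alpha\|\leqslant A(\|\alpha\|+\|d'^{-1}r\alpha\|)$ for all $\alpha$. Then
$\EE(d,\e/(2A^2))\leqslant\EE(d',\e)$ for $0<\e\leqslant1$.
\end{lem}
\begin{proof}
We have $\|d'^{-1}r\alpha\|\leqslant A\|\alpha\|/\sigma'_j$ on a subspace of codimension less
than $j$. The min-max principle gives $1/\sigma_j\leqslant2A^2\max(1,1/\sigma_j')$, and the
inequality follows term by term.
\end{proof}

\begin{lem}\label{lem-integer}
Let $A\geqslant1$. Suppose that $E^q=\Z^{r_q}$ with the standard metric, that
$\sum r_q\leqslant r$ and that $\|d\|\leqslant A$.
\begin{enumerate}
\item[(a)] We have $\EE(d,1)\leqslant r\log A$.
\item[(b)] Every subgroup of $H^q(E)/H^q(E)_\tors$ has covolume at least $A^{-r}$ in its span.
\item[(c)] The quotient of $E^q$ by a subgroup generated by any number of vectors of norm at most
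$A$ has at most $A^r$ torsion elements.
\end{enumerate}
\end{lem}
\begin{proof}
The number $(\det'd)^2$ is a positive integer, and all singular values are at most $A$. This gives
(a). For (b), let $z$ be the exterior product of integral cocycles representing a basis of the
subgroup, and let $w$ be that of a maximal independent set of columns of $d^{q-1}$. The covolume
is $\|z\wedge w\|/\|w\|\geqslant A^{-r}$. In (c), the order of the torsion is the index of the
subgroup in its saturation. This is at most the covolume of a maximal independent set of
generators.
\end{proof}

\subsection{Subgroups of finite index}\label{ss-sub}

By \cite{bms,tits}, the six matrices $E_{ij}^m$ generate a group containing $\Gamma_{m^2}$. A
subgroup $\Lambda$ of index $n$ contains a power of each $E_{ij}$ with exponent between $1$ and
$n$. Hence
\begin{equation}\label{eq-level}
\Gamma_N\subseteq\Lambda\quad\text{for some } N \text{ with } 3\leqslant N\leqslant3n^{12}.
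\end{equation}
A transvection is an element $1+y\otimes\xi\neq1$ of $\Gamma$ with $\xi(y)=0$. It is conjugate to
a power of $u$, and to $u$ itself if $y$ and $\xi$ are primitive. Let $\Fix(\gamma)$ be the fixed
point set of $\gamma$ in $\Gamma/\Lambda$, and let $\nu$ be the number of orbits of $u$ in
$\Gamma/\Lambda$. Estimates of the following kind are known (see \cite{seven}). We give a direct
proof, whose second step follows Bekka \cite{bek}.

\begin{prop}\label{prop-fix}
We have $\nu\leqslant Cn^{1-c}$. For each $\gamma\neq1$ we have $|\Fix(\gamma)|=o(n)$.
\end{prop}
\begin{proof}
\textit{Step 1. Transvections.}
Let $j\geqslant1$, suppose that $|\Fix(u^j)|=\alpha n>0$, and put $k=\lceil3/\alpha\rceil$. For
$1\leqslant s,t\leqslant k$, put $y_s=(1,s,s^2)$ and $\xi_{s,t}=(-s-ts^2,1,t)$. The $k^2$
elements $1+jy_s\otimes\xi_{s,t}$ are conjugate to $u^j$, so some conjugate $\Lambda'$ of
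$\Lambda$ contains at least $3k$ of them. Then three values of $s$ each occur with two values of
$t$. The covectors $\xi_{s,t},\xi_{s,t'}$ span a subgroup of index $|t-t'|$ in $y_s^\perp$. So
there is $m\leqslant jk^3$ such that $1+my_s\otimes\xi\in\Lambda'$ for these three $s$ and all
integral $\xi\in y_s^\perp$.

Let $g$ be the matrix with these three columns $y_s$, and let $\delta=|\det g|\in[1,k^3]$. Then
$\Lambda'$ contains all $gE_{il}^{m\delta}g^{-1}$, hence
$g\Gamma_{m^2\delta^2}g^{-1}\supseteq\Gamma_{m^2\delta^3}$. Thus $n\leqslant(jk)^C$, that is,
$|\Fix(u^j)|\leqslant4jn^{1-c}$. For every $T\geqslant1$ we get
$\nu\leqslant n/T+4T^2n^{1-c}$, and we take $T=n^{c/3}$.

\textit{Step 2. Other elements.}
Call $\gamma$ negligible if $|\Fix(\gamma)|=o(n)$. Let $t$ be a transvection. If all
$\gamma^{-1}t^j\gamma t^{-j}$ with $j\geqslant1$ are negligible, then so is $\gamma$. Indeed, the
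sets $\Fix(t^i\gamma t^{-i})$ then have equal sizes and pairwise intersections of size $o(n)$.
These commutators are nontrivial as soon as $t$ does not commute with $\gamma$.

Suppose that $\gamma\neq1$ fixes a primitive vector $y$. It normalizes the group
$U_y=\{1+y\otimes\xi:\xi(y)=0\}$. If it centralizes $U_y$, then it lies in $U_y$. Otherwise we take
a noncommuting $t\in U_y$, and the commutators lie in $U_y$. In both cases $\gamma$ is negligible
by Step 1. For arbitrary $\gamma\neq1$, take any noncommuting transvection $t$. Each commutator is
a product of two transvections, so it fixes a primitive vector and is negligible.
\end{proof}

\subsection{The symmetric space and analytic torsion}\label{ss-sym}

We view $S$ as the space of Euclidean norms $|\cdot|_x$ of determinant one on $\R^3$, with base
point $o$ and a $G$-invariant Riemannian metric. Choose an inner product on $V_\R$ for which
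$\mathfrak{so}(3)$ acts by skew-symmetric maps and symmetric matrices act by symmetric maps. The
flat bundle $F=S\times V_\C$ carries the $G$-invariant metric $h^F$ given by
$|v|_{go}=|g^{-1}v|$. The induced metric on $\det F$ is flat.

Since $a\neq b$, there is $\lambda_0>0$ with the following property. For every torsion-free
discrete subgroup $\Lambda\subseteq G$ and every unitary representation $\HH$ of $\Lambda$ on a
separable Hilbert space, the Hodge Laplacian on $L^2$-forms on $\Lambda\backslash S$ with values
in $F\otimes\HH$ satisfies
\begin{equation}\label{eq-gap}
\Delta\geqslant\lambda_0 .
\end{equation}
Indeed, by Kuga's lemma $\Delta$ is a difference of Casimir operators. The proof of
\cite[Lemma 4.1]{bv} bounds this difference from below uniformly over all irreducible unitary
representations of $G$, and one decomposes the representation induced from $\HH$.

Let $k_q(t)$ be the pointwise trace of $e^{-t\Delta}$ on $F$-valued $q$-forms on $S$. For
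$0<R\leqslant\infty$, put
\begin{equation}\label{eq-l2}
\mathcal M_R[\theta]=\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^R\theta(t)t^{s-1}dt,
\qquad t^{(2)}(V)=\frac12\sum_q(-1)^qq\,\mathcal M_\infty[k_q],
\end{equation}
where the integral is continued meromorphically from large $s$.

Let $X$ be a compact Riemannian manifold with totally geodesic boundary and
$\chi(X)=\chi(\partial X)=0$. Let $\mathcal L$ be a local system of lattices on $X$, with a metric
which is flat on the determinant. We use absolute boundary conditions and put
$b_q=\dim\ker\Delta_q$. The Cheeger--M\"uller theorem of Br\"uning and Ma \cite[Thm.~0.1]{bm},
whose boundary terms vanish under these hypotheses, combines with \eqref{eq-rt} to give
\begin{equation}\label{eq-cm}
\mathscr T(X):=\frac12\sum_q(-1)^qq\,\mathcal M_\infty\big[\Tr e^{-t\Delta_q}-b_q\big]
=\sum_q(-1)^q\log\frac{\Reg^q_{L^2}}{|H^q(X,\mathcal L)_\tors|}.
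\end{equation}
Here $\Reg^q_{L^2}$ is the covolume of the integral classes for the $L^2$-norm of harmonic forms.

The Borel--Serre bordification $\overline S$ \cite{bs} is contractible, and $\Gamma$ acts on it
properly and cocompactly. We have $\partial\overline S=Y_1\cup Y_2$. The components of $Y_1$,
$Y_2$ and $Y_1\cap Y_2$ are contractible, and they are indexed by the lines, the planes and the
complete flags in $\Q^3$, respectively. The group $\Gamma$ is transitive on each of these sets.

Finally, $S$ has a $\Gamma$-equivariant deformation retraction onto a simplicial complex $W$ of
dimension $3$ with finitely many orbits of simplices \cite{sou}. After subdivision, the finite
stabilizer $\Gamma_\sigma$ of a simplex $\sigma$ fixes it pointwise. Put
\[
M_\Lambda=L\otimes\Z[\Gamma/\Lambda],\qquad
\CC^\bullet_\Lambda=\Hom_\Gamma(C_\bullet(W),M_\Lambda)=\bigoplus_\sigma M_\Lambda^{\Gamma_\sigma},
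\]
where $\sigma$ runs through representatives of the orbits. Let $d_\Lambda$ be the differential.
We give $M_\Lambda$ the metric for which the tensor products of a fixed basis of $L$ with the
cosets are orthonormal. On the summand $M_\Lambda^{\Gamma_\sigma}$ we use instead a fixed
$\Gamma_\sigma$-invariant metric on $L$, which gives a uniformly equivalent norm. Each element of
$\Z\Gamma$ acts on $M_\Lambda$ with norm bounded independently of $\Lambda$. By Shapiro's lemma,
$\CC_\Lambda$ computes $H^\bullet(\Lambda,L)$ if $\Lambda$ is torsion-free, and
$\CC_\Lambda\otimes\Q$ always computes $H^\bullet(\Lambda,V)$.

\section{Finite dimensional model}\label{s-model}

In \S\ref{ss-u} we show that certain complexes can be replaced by integral complexes of small
rank. In \S\ref{ss-cusp} we show that one of them controls $\CC_\Lambda$.

\subsection{Complexes built from a transvection}\label{ss-u}

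Let $K_\bullet$ be the complex $\Z\Gamma\to\Z\Gamma$ given by right multiplication by $u-1$. It is
a free resolution of $\Z[\Gamma/\langle u\rangle]$. A \emph{$u$-complex} is a chain complex $D$ of
$\Z\Gamma$-modules with a finite filtration by subcomplexes whose successive quotients are
isomorphic to shifts of $K_\bullet$. We fix bases adapted to the filtration, so that
$D_\Lambda:=\Hom_\Gamma(D,M_\Lambda)$ is an orthogonal sum of copies of $M_\Lambda$.

\begin{prop}\label{prop-elim}
Fix a $u$-complex $D$. For every $\Lambda$ and every integer $T\geqslant2$, there are a complex
$(D_{\Lambda,T},d_T)$ of standard lattices of total rank at most $C(n/T+\nu)$, integral chain maps
$p:D_\Lambda\to D_{\Lambda,T}$ and $i:D_{\Lambda,T}\to D_\Lambda$, and an integral homotopy $h$,
such that
\[
pi=1,\qquad 1-ip=dh+hd,\qquad \|d_T\|,\|p\|,\|i\|,\|h\|\leqslant T^C .
\]
\end{prop}
\begin{proof}
Choose $\Sigma\subseteq\Gamma/\Lambda$ with $|\Sigma|\leqslant n/T+\nu$ which meets every set
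$\{\omega,u\omega,\dots,u^{T-1}\omega\}$. Write $M_\Lambda=M'\oplus M''$, where $M'$ is supported
on $\Sigma$ and $M''$ on its complement. The compression $u''$ of $u$ to $M''$ satisfies
$(u'')^T=0$. Since $u$ is unipotent on $V$, we have $\|(u'')^j\|\leqslant C(1+j)^C$. So $u''-1$
has an integral inverse of norm at most $T^C$.

We use Gaussian elimination. If a block $\phi$ of a differential is an isomorphism between direct
summands, then the complex deformation retracts onto a complex in which these two summands are
deleted. The new differential is the Schur complement, and all the maps involved are universal
polynomials in $\phi^{-1}$ and the blocks of the old differential.

The differential of $D_\Lambda$ is block triangular, with a fixed number of diagonal pieces
$\pm(u-1):M_\Lambda\to M_\Lambda$ and with bounded off-diagonal blocks. Eliminate $\pm(u''-1)$ in
one piece. The Schur complement is again block triangular, and the other diagonal pieces are
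unchanged. After doing this in every piece, only the copies of $M'$ remain.
\end{proof}

\subsection{A model for the cusps}\label{ss-cusp}

\begin{prop}\label{prop-model}
There are a $u$-complex $D$ and a chain map $\phi:D\to C_\bullet(W)$ of $\Z\Gamma$-modules with
the following property. Let $\alpha\in\CC_\Lambda\otimes\R$ and $\beta\in D_\Lambda\otimes\R$
satisfy $d_\Lambda\alpha=0$ and $\phi^*\alpha=d\beta$. Then $\alpha$ is exact, and
\begin{equation}\label{eq-model}
\|d_\Lambda^{-1}\alpha\|\leqslant C(\|\alpha\|+\|\beta\|).
\end{equation}
\end{prop}
\begin{proof}
\textit{Step 1. Construction of $D$.}
In the derived category of $\Q\Gamma$-modules, the objects isomorphic to some $D\otimes\Q$, with
$D$ a $u$-complex, form a triangulated subcategory. Indeed, a morphism between two such complexes
is represented by a chain map, a nonzero multiple of which is integral, and the cone of this
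multiple is a $u$-complex. The direct summands of these objects form a thick subcategory
$\mathcal D$, which contains $\Q[\Gamma/\langle u\rangle]$.

Let $H'\subseteq H$ be subgroups of $\Gamma$, with $H'$ normal in $H$ and
$\Q[\Gamma/H']\in\mathcal D$. If $H/H'$ is finite, then $\Q[\Gamma/H]$ is a summand of
$\Q[\Gamma/H']$. If $H/H'$ is free of finite rank $r$, there is an exact sequence
\[
0\to\Q[\Gamma/H']^r\to\Q[\Gamma/H']\to\Q[\Gamma/H]\to0 .
\]
In both cases $\Q[\Gamma/H]\in\mathcal D$. The stabilizer in $\Gamma$ of a line or of a plane is
$\mathrm{GL}_2(\Z)\ltimes\Z^2$, and that of a flag is a finite extension of the Heisenberg group.
Each is reached from a conjugate of $\langle u\rangle$ by three such steps. By the Mayer--Vietoris
triangle of $Y_1\cup Y_2$, the singular chain complex $E$ of $\partial\overline S$ over $\Q$ lies
in $\mathcal D$.

Choose $D$ such that $E$ is a summand of $D\otimes\Q$. Let $\phi$ be an integral chain map
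representing a nonzero multiple of $D\otimes\Q\to E\to\Q\simeq C_\bullet(W)\otimes\Q$. Then the
augmentation $E\to\Q$ factors through $\phi\otimes\Q$.

\textit{Step 2. Use of the spectral gap.}
Let $\HH$ be the Hilbert sum of the $\ell^2(\Gamma/\Lambda)$ over all $\Lambda$ of finite index.
Consider a class in the ordinary (unreduced) cohomology $H^\bullet(\Gamma,V\otimes\HH)$ which is
killed by $\phi^*$. By Step 1, it vanishes in the equivariant cohomology of $\partial\overline S$.
So its restriction to $\Gamma_3$ is represented by a smooth closed form $\omega$ on
$\Gamma_3\backslash S$ with compact support and values in $F\otimes\HH$. By \eqref{eq-gap} we have
$\omega=d(d^*\Delta^{-1}\omega)$, and the primitive is smooth by elliptic regularity. Restriction
to $\Gamma_3$ is injective, so the class is zero.

The pairs $(\alpha,\beta)$ with coefficients in $V\otimes\HH$ such that $d\alpha=0$ and
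$\phi^*\alpha=d\beta$ form a Hilbert space. We have shown that
$(\alpha,\beta)\mapsto d^{-1}\alpha$ is defined on all of it. This map has a closed graph, so it is
bounded. Restricting it to the summand $\ell^2(\Gamma/\Lambda)$ gives \eqref{eq-model}.
\end{proof}

\section{Limit formula for the torsion}\label{s-main}

The deformation is constructed in \S\ref{ss-def}. In \S\ref{ss-inter} we state the intermediate
results and derive the two main theorems from them.

\subsection{A deformation along the neck}\label{ss-def}

For $x=go$ and $v\in\mathfrak{sl}_3(\R)$, let $|v|_x$ be the Hilbert--Schmidt norm of $g^{-1}vg$.
Define a $\Gamma$-invariant function on $S$ by
\[
\rho(x)=\log\sum_{0\neq v\in\mathfrak{sl}_3(\Z)}|v|_x^{-9}.
\]

\begin{lem}\label{lem-rho}
The function $\rho$ is smooth, bounded below and proper modulo $\Gamma$. Its covariant derivatives
of each positive order are bounded, and $|d\rho|\geqslant c$ wherever $\rho$ is large. For
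$R\geqslant1$ we have $\vol(\Gamma\backslash\{\rho\geqslant R\})\leqslant Ce^{-cR}$, and
\begin{equation}\label{eq-disp}
\mathrm{dist}(x,\gamma x)\geqslant c\log N-CR
\qquad\text{if } \rho(x)\leqslant R,\ 1\neq\gamma\in\Gamma_N,\ N\geqslant3 .
\end{equation}
\end{lem}
\begin{proof}
By homogeneity, the $j$-th derivative of $x\mapsto|v|_x^{-9}$ is bounded by $C_j|v|_x^{-9}$. This
gives the bounds on the derivatives of $\rho$.

By reduction theory we may assume that $x=\omega\mathsf a o$, where $\omega$ lies in a fixed
compact set of upper unipotent matrices and
$\mathsf a=\mathrm{diag}(\mathsf a_1,\mathsf a_2,\mathsf a_3)$ satisfies
$\mathsf a_i/\mathsf a_{i+1}\geqslant\sqrt3/2$. Since $\mathsf a^{-1}\omega\mathsf a$ is bounded,
$|v|_x$ is comparable to $\max_{i,j}|v_{ij}|\mathsf a_j/\mathsf a_i$. So the shortest nonzero
integral $v$ has length comparable to $\ell=\mathsf a_3/\mathsf a_1$, and $|v|_x\geqslant c$ unless
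$v$ is strictly upper triangular. At most $C(1+r/\ell)^8$ integral $v$ have length at most $r$.
Hence $e^{\rho(x)}$ is comparable to $\ell^{-9}$, and the $v$ which are not strictly upper
triangular contribute $O(\ell^{-8})$ to it.

Along the geodesic $\omega\mathsf a\,\mathrm{diag}(e^t,1,e^{-t})o$, the derivative of $\log|v|$ is
at most $-1$ for strictly upper triangular $v$, and it lies in $[-2,2]$ for all $v$. So the
derivative of $\rho$ is at least $9-C\ell$. This bounds $|d\rho|$ from below.

The volume estimate holds because the invariant measure is a multiple of
$\ell^2\,d\omega\,d^\times\mathsf a$. If $\rho(x)\leqslant R$, then
$\mathrm{dist}(o,x)\leqslant CR$. As $\Gamma_N$ is normal, and as each of its nontrivial elements
has an entry of absolute value at least $N-1$, we get \eqref{eq-disp}.
\end{proof}

Fix a smooth nondecreasing function $\psi$ with $\psi(r)=r$ for $r\leqslant1/2$ and $\psi(r)=1$ for
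$r\geqslant2$. For $R\geqslant R_0$, where $R_0$ is a large constant, put
\[
\Psi_R(x,s)=s^2-\psi(R-\rho(x)),\qquad
Z_R=\Psi_R^{-1}(0)\subseteq S\times\R,\qquad X_R=Z_R\cap\{s\geqslant0\}.
\]
We give $Z_R$ the induced metric and the pullback of $(F,h^F)$. By Lemma \ref{lem-rho},
$|d\Psi_R|\geqslant c$ on $Z_R$, and all derivatives of $\Psi_R$ are bounded near $Z_R$, uniformly
in $R$. So $Z_R$ is a smooth hypersurface with a tubular neighborhood of uniform width, and
$(Z_R,F,h^F)$ has bounded geometry uniformly in $R$.

The reflection $\iota(x,s)=(x,-s)$ is an isometry, so $\partial X_R$ is totally geodesic. The
projection maps $X_R$ homeomorphically onto $\{\rho\leqslant R\}$, which is a deformation retract
of $S$. It is an isometry over $\{\rho\leqslant R-2\}$. For $N\geqslant3$, put
\[
X_{N,R}=\Gamma_N\backslash X_R,\qquad Z_{N,R}=\Gamma_N\backslash Z_R .
\]
Then $X_{N,R}$ is a compact classifying space for $\Gamma_N$. Its Euler characteristic vanishes by
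\cite{har}, and so does $\chi(\partial X_{N,R})=2\chi(X_{N,R})$. Thus \eqref{eq-cm} applies to it.

Let $\mathcal A_{N,R}$ be the complex of $F$-valued $L^2$-forms on $X_{N,R}$ whose differential is
in $L^2$, with the graph norm. The associated Laplacian is the one with absolute boundary
conditions. The next statement is a uniform version of the de Rham theorem of Dodziuk \cite{dod}.

\begin{prop}\label{prop-derham}
For $N\geqslant3$ and $R\geqslant R_0$, there is a homotopy equivalence between
$\CC_{\Gamma_N}\otimes\C$ and $\mathcal A_{N,R}$ which induces the de Rham isomorphism, and whose
maps and homotopies have norm at most $e^{CR}$.
\end{prop}
\begin{proof}
The time-dependent vector field $-(\partial_R\Psi_R)\nabla\Psi_R/|\nabla\Psi_R|^2$ and its
covariant derivative are uniformly bounded on $Z_R$. Its flow commutes with $\Gamma$ and $\iota$,
and maps $X_{R_0}$ onto $X_R$. It moves points by at most $CR$. By Gronwall's lemma, it changes the
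Riemannian metric and $h^F$ by factors at most $e^{CR}$. So we may assume that $R=R_0$.

Use the equivariant map $X_{R_0}\to W$ to choose a smooth equivariant partition of unity $(\mu_w)$
subordinate to the preimages of the open stars of the vertices $w$. The Whitney map
\[
\alpha\mapsto\sum\alpha(w_0,\dots,w_q)\,\mu_{w_0}\,d\mu_{w_1}\wedge\dots\wedge d\mu_{w_q}
\]
is a bounded chain map from the Hilbert sum over $N$ of the $\CC_{\Gamma_N}\otimes\C$ to that of
the $\mathcal A_{N,R_0}$. These sums are the equivariant cochains and forms with coefficients in
$V\otimes\bigoplus_N\ell^2(\Gamma/\Gamma_N)$. The $L^2$ Poincar\'e lemma on balls and half-balls
holds with Hilbert space coefficients, so the usual proof of de Rham's theorem shows that this map
is a quasi-isomorphism. Its cone is an exact complex of Hilbert spaces with bounded differential
$\delta$. Hence $\delta^*(\delta\delta^*+\delta^*\delta)^{-1}$ is a bounded contraction of the
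cone, and it respects the sum over $N$. Its blocks are the required inverse and homotopies.
\end{proof}

\subsection{Three intermediate results}\label{ss-inter}

\begin{thm}\label{thm-small}
There is $\e_0>0$ such that, for all $\Lambda$,
\begin{align}
\dim H^\bullet(\Lambda,V)&\leqslant Cn^{1-c},\label{eq-betti}\\
\EE(d_\Lambda,\e)&\leqslant Cn(\e^c+n^{-c})\qquad\text{for } 0<\e\leqslant\e_0,\label{eq-small}\\
\log|H^q(\Lambda,L)_\tors|&\leqslant Cn^{1-c}\qquad\text{for } q\leqslant2 .\label{eq-low}
\end{align}
\end{thm}

\begin{thm}\label{thm-reg}
For all $\Lambda$ and $q$ we have $|\log\Reg^q(\CC_\Lambda)|\leqslant Cn^{1-c}$.
\end{thm}

\begin{thm}\label{thm-an}
There is $\kappa>0$ such that, for $R=\kappa\log N\gg1$,
\[
\mathscr T(X_{N,R})=[\Gamma:\Gamma_N]\big(\tau_V+O(N^{-c})\big).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-principal}]
Take $\Lambda=\Gamma_N$, so that $n\geqslant N$, and apply \eqref{eq-cm} to $X_{N,R}$ with
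$R=\kappa\log N$. By Proposition \ref{prop-derham} and \eqref{eq-betti},
\[
\big|\log\Reg^q_{L^2}-\log\Reg^q(\CC_\Lambda)\big|\leqslant CRn^{1-c}.
\]
So the regulators contribute $O(nN^{-c})$, by Theorem \ref{thm-reg}. The same holds for the torsion
in degrees $q\leqslant2$, by \eqref{eq-low}. The cohomology vanishes in degrees $q>3=\dim W$. The
result now follows from Theorem \ref{thm-an}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\textit{Step 1. We may replace $H^q(\Lambda,L)$ by $H^q(\CC_\Lambda)$.}
Consider the spectral sequence
\[
E_1^{p,q}=\bigoplus_{\dim\sigma=p}H^q(\Gamma_\sigma,M_\Lambda)\Longrightarrow H^{p+q}(\Lambda,L),
\]
whose row $q=0$ is $\CC_\Lambda$. For $q>0$, the free orbits of $\Gamma_\sigma$ in
$\Gamma/\Lambda$ contribute nothing. There are $o(n)$ other orbits by Proposition \ref{prop-fix},
and each contributes a finite group whose order is bounded in terms of $q$. So for fixed $q$ the
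kernel and the cokernel of $H^q(\CC_\Lambda)\to H^q(\Lambda,L)$ have order $e^{o(n)}$. The orders
of the two torsion subgroups therefore agree up to a factor $e^{o(n)}$. With \eqref{eq-low}, this
proves the theorem for $q\neq3$.

\textit{Step 2. The limit exists for $q=3$.}
By Step 1, \eqref{eq-rt} and Theorem \ref{thm-reg},
\begin{equation}\label{eq-h3}
\log|H^3(\Lambda,L)_\tors|
=\sum_q(-1)^q\big(\log{\det}'d_\Lambda^q+\log\covol\CC^q_\Lambda\big)+o(n).
\end{equation}
The lattice $M_\Lambda^{\Gamma_\sigma}$ is an orthogonal sum over the orbits of $\Gamma_\sigma$,
and each summand depends only on the type of the orbit. All but $o(n)$ orbits are free, so
$n^{-1}\log\covol\CC_\Lambda^q$ converges.

The orthogonal projection onto the $\Gamma_\sigma$-invariants is the average over $\Gamma_\sigma$.
So $(d^q_\Lambda)^*d^q_\Lambda$, extended by zero, is a finite sum $\sum A_\gamma\otimes\gamma$
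acting on $V_\R^r\otimes\ell^2(\Gamma/\Lambda)$, where $r$ and the matrices $A_\gamma$ do not
depend on $\Lambda$. By Proposition \ref{prop-fix}, the trace of each of its powers, divided by
$n$, converges. Hence $n^{-1}\sum_jg(\sigma_j)$ converges for every continuous $g$ which vanishes
near $0$, the sum being over the nonzero singular values of $d_\Lambda^q$.

Choose such a $g$ with $|g|\leqslant|\log|$ and $g=\log$ on $[\e^2,\infty)$. Then
\[
\Big|\log{\det}'d^q_\Lambda-\sum_jg(\sigma_j)\Big|
\leqslant2\sum_{\sigma_j<\e^2}\log(1/\sigma_j)\leqslant4\EE(d_\Lambda,\e).
\]
Using \eqref{eq-small} and letting $\e\to0$, we see that $n^{-1}\log\det'd_\Lambda^q$ converges.

Thus \eqref{eq-h3}, divided by $n$, has a limit over all subgroups of finite index. By Theorem
\ref{thm-principal} this limit is $\tau_V$.
\end{proof}

\section{Small eigenvalues}\label{s-small}

Here we deduce Theorem \ref{thm-small}, and the lower bound in Theorem \ref{thm-reg}, from the
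model of \S\ref{s-model}. Take $D$ and $\phi$ from Proposition \ref{prop-model}, apply Proposition
\ref{prop-elim}, and put
\[
r_T=p\phi^*:\CC_\Lambda\to D_{\Lambda,T}.
\]
This is an integral chain map of norm at most $T^C$, and it is injective on real cohomology. For
$T=n+1$ the rank of $D_{\Lambda,T}$ is at most $C\nu$.

\begin{proof}[Proof of Theorem \ref{thm-small}]
\textit{Step 1. Betti numbers and singular values.}
The injectivity of $r_{n+1}$ gives $\dim H^\bullet(\Lambda,V)\leqslant C\nu$. With Proposition
\ref{prop-fix}, this proves \eqref{eq-betti}.

If $\alpha$ is exact, then $\phi^*\alpha=d\beta$ with $\beta=id_T^{-1}r_T\alpha+h\phi^*\alpha$. By
\eqref{eq-model},
\[
\|d_\Lambda^{-1}\alpha\|\leqslant T^C\big(\|\alpha\|+\|d_T^{-1}r_T\alpha\|\big).
\]
Lemmas \ref{lem-compare} and \ref{lem-integer}(a) give a constant $C_1$ such that
\[
\EE(d_\Lambda,T^{-C_1})\leqslant\EE(d_T,1)\leqslant C(n/T+\nu)\log T .
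\]
Taking $T=\min(\lfloor\e^{-1/C_1}\rfloor,n+1)$, we obtain \eqref{eq-small} with $\e_0=2^{-C_1}$.

\textit{Step 2. Torsion in low degrees.}
As in \cite{agn}, we use the fact that consecutive terms commute in the generating sequence
\[
(t_1,\dots,t_6)=(E_{12},E_{13},E_{23},E_{21},E_{31},E_{32}).
\]
Take five $2$-tori, and label the two circles of the $j$-th torus by $t_j$ and $t_{j+1}$. Join
equally labelled circles by cylinders. The fundamental group of the resulting complex maps onto
$\Gamma$. Let $D'$ be the cellular chain complex of the corresponding $\Gamma$-covering. The space
is built from circles by attaching cylinders, and all the labels are conjugate to $u$. So $D'$ is
a $u$-complex. As $\Gamma$ is finitely presented, attaching finitely many $2$-cells yields a
complex with fundamental group $\Gamma$.

Let $L^*=\Hom(L,\Z)$. Then $H_0(\Lambda,L^*)$ is the degree $0$ homology of the $\Z$-dual of
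$D'_\Lambda$. Likewise $H_1(\Lambda,L^*)$ is the quotient of its degree $1$ homology by the
boundaries of the new cells, which are generated by cycles of bounded norm. Transpose the
equivalence of Proposition \ref{prop-elim} for $D'$, with $T=n+1$. For $q=0,1$, we find that
$H_q(\Lambda,L^*)$ embeds in the quotient of a standard lattice of rank at most $C\nu$ by a
subgroup generated by vectors of norm at most $T^C$. By Lemma \ref{lem-integer}(c),
\[
\log|H^{q+1}(\Lambda,L)_\tors|=\log|H_q(\Lambda,L^*)_\tors|\leqslant C\nu\log(n+1).
\]
Since $H^0$ is torsion-free, \eqref{eq-low} follows.
\end{proof}

Applying Lemma \ref{lem-integer}(b) to the image of the integral cohomology under $r_{n+1}$, we
also get
\begin{equation}\label{eq-reg-lower}
\log\Reg^q(\CC_\Lambda)\geqslant-C\nu\log(n+1)\geqslant-Cn^{1-c}.
\end{equation}

\section{Regulators and modular symbols}\label{s-reg}

This section is devoted to the upper bound in Theorem \ref{thm-reg}. We construct integral classes
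in \S\ref{ss-symb} and bound $\dim H^2$ from above in \S\ref{ss-dim}. In \S\ref{ss-per} we compute
the periods of these classes at the cusps, and in \S\ref{ss-span} we show that they span.

Throughout, $N\geqslant3$ and $k=a+b+3$. Let $\Gamma'_N\subseteq\SL_2(\Z)$ be the principal
congruence subgroup of level $N$, and let $\mathcal S_k$ be its space of cusp forms of weight $k$.
Let $h_N$ be the number of unimodular vectors in $(\Z/N)^3$ up to sign. It is the number of
$\Gamma_N$-orbits of lines in $\Q^3$, and also of planes.

\subsection{Modular symbols}\label{ss-symb}

We realize $V^*$ as the space of polynomials in a vector $y$ and a covector $\xi$, of bidegree
$(a,b)$, which are killed by $\sum_i\partial_{y_i}\partial_{\xi_i}$. Evaluation at $(y,\xi)$
defines an element $v(y,\xi)\in V$, equivariantly. After rescaling $L$, we may assume that
$v(y,\xi)\in L$ for integral $(y,\xi)$.

For $\xi(y)>0$, put
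\[
S_{y,\xi}=\{x\in S: y\perp_x\ker\xi\}=\{x\in S:|y|_x|\xi|_x=\xi(y)\}.
\]
This is the zero set of the submersion $x\mapsto\langle y,\cdot\rangle_x\in(\ker\xi)^*$. We orient
$\ker\xi$ by means of $\xi$. Then $S_{y,\xi}$ is a cooriented submanifold of codimension $2$, which
depends $G$-equivariantly on $(y,\xi)$.

Let $Q\geqslant1$ be an integer, and let $\varphi(y,\xi)$ be a complex function of integral pairs
which depends only on their classes modulo $N$. Put
\begin{equation}\label{eq-theta}
\Theta_Q(\varphi)=\sum_{\xi\text{ primitive}}\ \sum_{y\in\Z^3,\ \xi(y)=Q}
\varphi(y,\xi)\,S_{y,\xi}\otimes v(y,\xi).
\end{equation}
If $S_{y,\xi}$ meets a given compact set, then $|y|_o|\xi|_o\leqslant CQ$, so that
$|y|_o,|\xi|_o\leqslant CQ$. The sum is therefore locally finite, and it is $\Gamma_N$-invariant.
We use the same symbol for its Poincar\'e dual in $H^2(\Gamma_N,V_\C)$. This class is integral if
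$\varphi$ takes integer values. For $\gamma\in\Gamma$ we have
$\gamma^{-1}\Theta_Q(\varphi)=\Theta_Q(\varphi\circ\gamma)$.

\begin{lem}\label{lem-size}
If $|\varphi|\leqslant1$, then the norm of $\Theta_Q(\varphi)$ in
$H^2(\CC_{\Gamma_N}\otimes\C)$ is at most $(NQ)^C$.
\end{lem}
\begin{proof}
The cooriented submanifolds $S_{y,\xi}$ form one $G$-orbit. Each is homogeneous under its
stabilizer, which acts by isometries. So we can choose Thom forms for them equivariantly, uniformly
bounded and supported within distance $1$. Replacing each $S_{y,\xi}$ in \eqref{eq-theta} by its
Thom form, we obtain a closed form representing $\Theta_Q(\varphi)$. On a fixed compact set it is
bounded by $CQ^{6+a+b}$. The same is true for every $\varphi\circ\gamma$, so this bound holds on
all of $\{\rho\leqslant R_0\}$. We conclude with Proposition \ref{prop-derham}.
\end{proof}

\begin{thm}\label{thm-span}
There is $C_2>0$ such that, for all $N\geqslant3$, the classes $\Theta_Q(\varphi)$ with
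$Q\leqslant N^{C_2}$ span $H^2(\Gamma_N,V_\C)$.
\end{thm}

\subsection{The dimension of $H^2$}\label{ss-dim}

The following count is of a classical kind; compare \cite{les}.

\begin{lem}\label{lem-dim}
We have $\dim H^2(\Gamma_N,V)\leqslant2h_N\dim\mathcal S_k+h_N\mathbf 1_{b=0}$.
\end{lem}
\begin{proof}
Let $Y=\Gamma_N\backslash\partial\overline S$, a closed oriented $4$-manifold. By \eqref{eq-gap},
as in the proof of Proposition \ref{prop-model}, $H^2(\Gamma_N,V)$ injects into $H^2(Y,V)$, and
likewise for $V^*$. The two images annihilate each other under Poincar\'e duality, by Stokes'
formula. They have the same dimension, because $g\mapsto{}^tg^{-1}$ preserves $\Gamma_N$. Hence
\[
2\dim H^2(\Gamma_N,V)\leqslant\dim H^2(Y,V).
\]
Let $r^q$ be the restriction map in degree $q$ from $\Gamma_N\backslash(Y_1\sqcup Y_2)$ to
$\Gamma_N\backslash(Y_1\cap Y_2)$. Then
$\dim H^2(Y,V)=\dim\operatorname{coker}r^1+\dim\ker r^2$.

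Each $\Gamma_N\backslash Y_i$ has $h_N$ components, with fundamental group
$\Gamma_N'\ltimes(N\Z)^2$. Let $\mathfrak u_i$ be the corresponding nilradical. By the theorems of
van Est and Hochschild--Serre, the $q$-th cohomology of such a component has the subspace
$H^1(\Gamma_N',H^{q-1}(\mathfrak u_i,V))$, with quotient $H^0(\Gamma_N',H^q(\mathfrak u_i,V))$. By
Kostant's theorem \cite{kos}, the $\SL_2$-modules $H^j(\mathfrak u_i,V)$ for $j=0,1,2$ are
$\Sym^b,\Sym^{k-2},\Sym^a$ for one value of $i$, and $\Sym^a,\Sym^{k-2},\Sym^b$ for the other.

A component of $\Gamma_N\backslash(Y_1\cap Y_2)$ has cohomology $H^\bullet(\mathfrak n,V)$, where
$\mathfrak n$ is the Heisenberg algebra. For $q=1,2$, Kostant's theorem shows that
$H^q(\mathfrak n,V)$ is the direct sum of the two lines
$H^1(\mathfrak n/\mathfrak u_i,H^{q-1}(\mathfrak u_i,V))$, which correspond to the two Weyl elements
of length $q$. So, on the subspaces above, $r^q$ is a direct sum of restriction maps from spaces
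$H^1(\Gamma_N',\Sym^j)$ to the cusps of $\Gamma'_N$.

Such a map is onto if $j>0$, and it has a one dimensional cokernel if $j=0$. For $j=k-2$ its kernel
has dimension $2\dim\mathcal S_k$, by the Eichler--Shimura isomorphism. As $a>0$, we get
\[
\dim\operatorname{coker}r^1\leqslant h_N\mathbf 1_{b=0},\qquad
\dim\ker r^2\leqslant4h_N\dim\mathcal S_k+h_N\mathbf 1_{b=0}.\qedhere
\]
\end{proof}

\subsection{Periods at the cusps}\label{ss-per}

Write $y=(\bar y,y_3)$ and $\xi=(\bar\xi,\xi_3)$. We use coordinates $(z,\eta,t)$ on $S$, with $z$
in the upper half-plane $\mathbb H$, $\eta\in(\R^2)^*$ and $t>0$, defined by
\[
|y|^2=t\,\frac{|y_1-zy_2|^2}{\im z}+t^{-2}\big(y_3-\eta(\bar y)\big)^2 .
\]
Let $P\subseteq\Gamma$ be the stabilizer of $e_3$, and let $B\subseteq P$ be the stabilizer of
$e_2^*$. An element $p=\left(\begin{smallmatrix}\bar p&0\\ \eta'&1\end{smallmatrix}\right)$ of $P$
maps $(z,\eta,t)$ to $(\bar pz,(\eta+\eta')\bar p^{-1},t)$.

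Define a linear map $\Pi$ from $\Sym^{k-2}\C^2$ to $1$-forms in $\eta$, with values in polynomials
in $(y,\xi)$, by
\[
\Pi(w^{k-2})=\det(\bar y,w)^a\,\big(\bar\xi(w)+\xi_3\eta(w)\big)^b\,d\eta(w),\qquad w\in\C^2 .
\]
These forms are closed. They take values in $V_\C^*$, because they do not involve $y_3$ and
$\det(w,w)=0$. The expression is invariant under the simultaneous action of $P$ on $y,\xi,\eta,w$.

For $f\in\mathcal S_k$, put $\phi_f=f(z)w_z^{k-2}dz$, where $w_z=(z,1)$. Near each cusp, subtract
from $\phi_f$ the differential of a cutoff of the primitive which vanishes at that cusp. This gives
a closed $\Gamma'_N$-equivariant form $\phi_f^c$, with compact support modulo $\Gamma'_N$, which
has the same integral as $\phi_f$ between any two cusps. Then $\Pi(\phi_f^c)$ is a closed
$V_\C^*$-valued $2$-form with compact support on
$(\Gamma_N\cap P)\backslash(\mathbb H\times(\R^2)^*)$. For $\alpha\in H^2(\Gamma_N,V_\C)$, let
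$\langle\alpha,f\rangle$ be the integral of $\alpha\wedge\Pi(\phi^c_f)$ over the quotient of a
slice $\{t=\mathrm{const}\}$. It does not depend on $t$.

Let $\mathcal F$ be the space of families $\mathbf f=(f_\gamma)_{\gamma\in\SL_3(\Z/N)}$ in
$\mathcal S_k$ such that $f_{\gamma p}=f_\gamma|_k\bar p$ for all $p\in P$. There are $2h_N$ double
cosets in $\Gamma_N\backslash\Gamma/P$, so
\begin{equation}\label{eq-dimF}
\dim\mathcal F=2h_N\dim\mathcal S_k .
\end{equation}
Fix representatives $\gamma$ of these double cosets, and put
$I_{\mathbf f}(\alpha)=\sum_\gamma\langle\gamma^{-1}\alpha,f_\gamma\rangle$.

\begin{prop}\label{prop-period}
Up to a sign which does not depend on $\mathbf f$ or $\varphi$, the number
$I_{\mathbf f}(\Theta_Q(\varphi))$ equals
\begin{equation}\label{eq-period}
N\sum_{\gamma\in\Gamma_N\backslash\Gamma/B}\ \sum_{\substack{r\bmod NQ\\ s\bmod N}}
\varphi\big(\gamma(r,Q,s),\gamma e_2^*\big)\int_{r/Q}^{i\infty}f_\gamma(z)(Qz-r)^{a+1}dz .
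\end{equation}
\end{prop}
\begin{proof}
We compute $\langle\Theta_Q(\varphi),f\rangle$ by integrating $\Pi(\phi^c_f)$ over the intersection
of the cycle with a slice. Let $(z,\eta)$ range over a compact set whose translates cover a
neighborhood of the support. If $\bar y\neq0$, then $|y|\geqslant c't^{1/2}$, where $c'>0$ depends
on this compact set. If $\xi_3\neq0$, then $|\xi|\geqslant t$. So for large $t$ only the pairs with
$\bar y=0$ or $\xi_3=0$ occur. In both cases $S_{y,\xi}$ is a product with the $t$-axis, so it is
transverse to the slice.

If $\bar y=0$, then $S_{y,\xi}=\{\eta=-\bar\xi/\xi_3\}$. The form $\Pi(\phi_f^c)$ vanishes on this
submanifold, since each of its terms contains $d\eta$.

The primitive $\xi$ with $\xi_3=0$ form the orbit $P/B$ of $e_2^*$. Take first $\xi=e_2^*$ and
$y=(r,Q,s)$. Then
\[
S_{y,\xi}=\{\mathrm{Re}\,z=r/Q,\ r\eta_1+Q\eta_2=s\},
\]
and the value of $\Pi(w_z^{k-2})$ at $(y,\xi)$ is $(r-Qz)^a(z\,d\eta_1+d\eta_2)$. The group
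$\Gamma_N\cap B$ is generated by the translations of $\eta$ by $(N\Z)^2$ and by an element which
replaces $r$ by $r+NQ$. Fix $r$ and the class of $s$ modulo $N$. The corresponding lines project to
the curve $\{r\eta_1+Q\eta_2\equiv s\bmod N\}$ in $\R^2/(N\Z)^2$, whose homology class is
$\pm N(-Q,r)$. Integration over this curve gives $\pm N(r-Qz)^{a+1}$. The sign does not depend on
$(r,s)$, because these submanifolds are translates of each other under the connected real
Heisenberg group containing $B$. It remains to integrate in $z$ between the cusps $r/Q$ and
$\infty$, and there $\phi_f^c$ may be replaced by $\phi_f$.

For $\xi=pe_2^*$, the same computation applies with $\varphi\circ p$ and $f|_k\bar p$. Summing over
$p\in(\Gamma_N\cap P)\backslash P/B$, and then over $\Gamma_N\backslash\Gamma/P$, we get
\eqref{eq-period}. Its summands do not depend on the choice of representatives.
\end{proof}

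\subsection{Spanning by symbols of small height}\label{ss-span}

\begin{proof}[Proof of Theorem \ref{thm-span}]
Put $\varphi_1(y,\xi)=\mathbf e(-y_1/N)\,\mathbf 1_{\xi\equiv e_2^*}$, and put
$\varphi_\beta=\varphi_1\circ\beta^{-1}$ for $\beta\in\SL_3(\Z/N)$. Let $\mathcal V_H$ be the span
of the classes $\Theta_Q(\varphi_\beta)$ with $Q\leqslant H$.

\textit{Step 1. The periods are Dirichlet series.}
Let $0\neq\mathbf f\in\mathcal F$, normalized by $\sup_{\gamma,z}(\im z)^{k/2}|f_\gamma(z)|=1$.
Write
\[
f_\gamma(z)=\sum_{l\geqslant1}l^{a+2}\,\mathsf c(\gamma,l)\,\mathbf e(lz/N).
\]
Parseval's formula on the line $\im z=N/X$ gives
$\sum_{X<l\leqslant2X}|\mathsf c(\gamma,l)|^2\leqslant CX^{k-2a-4}$. Since $a>b$, we have
$k-2a-4\leqslant-2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-abs}
\sum_{X<l\leqslant2X}|\mathsf c(\gamma,l)|\leqslant CX^{-1/2}\qquad\text{for } X\geqslant1/2 .
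\end{equation}
So we may integrate term by term. The integral in \eqref{eq-period} equals
$\sum_l\mathsf c(\gamma,l)\mathbf e(lr/NQ)$ times a nonzero constant depending only on $a,N,Q$.

Take $\varphi=\varphi_1$ in \eqref{eq-period}. The condition $\gamma e_2^*\equiv e_2^*$ says that
the second row of $\gamma$ is $(0,1,0)$ modulo $N$. The sum over $s$ vanishes unless
$\gamma_{13}\equiv0$. The remaining double cosets are represented by
$\delta_j=\mathrm{diag}(j,1,j^{-1})$ with $j\in(\Z/N)^\times$, for which the weight is
$\mathbf e(-jr/N)$. The sum over $r$ then selects the terms with $l\equiv jQ\bmod NQ$. The same
computation applies to $\varphi_\beta$. Thus $I_{\mathbf f}(\Theta_Q(\varphi_\beta))$ is a nonzero
multiple of
\[
A(\beta,Q)=\sum_{m\geqslant1,\ (m,N)=1}\mathsf c(\beta\delta_m,Qm).
\]

\textit{Step 2. M\"obius inversion.}
The number $\mathsf d(l)$ of divisors of $l$ is $O(l^{1/4})$. By \eqref{eq-abs}, the double series
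implicit in the inversion formula
\[
\mathsf c(\beta,Q)=\sum_{(m,N)=1}\mu(m)\,A(\beta\delta_m,Qm)
\]
converges absolutely, so the formula is valid. Suppose that $I_{\mathbf f}$ vanishes on
$\mathcal V_H$, where $H\geqslant1$. Then only the terms with $Qm>H$ remain. For all $\beta$ and
$Q$ we get
\[
|\mathsf c(\beta,Q)|\leqslant\sum_{j\in(\Z/N)^\times}\ \sum_{l>H}\mathsf d(l)\,
|\mathsf c(\beta\delta_j,l)|\leqslant CNH^{-1/4}.
\]
Since $f_{\gamma p}=f_\gamma|_k\bar p$, the supremum which normalizes $\mathbf f$ may be taken over
$\im z\geqslant1/2$. Therefore
\[
1\leqslant CNH^{-1/4}\sup_{\lambda\geqslant1/2}\lambda^{k/2}\sum_{l\geqslant1}l^{a+2}e^{-2\pi l\lambda/N}
\leqslant N^CH^{-1/4}.
\]
This fails for $H=N^{C_2}$ with $C_2$ large. For this $H$, the linear map
$\mathbf f\mapsto I_{\mathbf f}|_{\mathcal V_H}$ is injective. By \eqref{eq-dimF},
$\dim\mathcal V_H\geqslant2h_N\dim\mathcal S_k$. If $b>0$, Lemma \ref{lem-dim} finishes the proof.

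\textit{Step 3. The case $b=0$.}
We need $h_N$ further classes. Let $U=\{1+w\otimes e_2^*:w\in\R e_1+\R e_3\}$. Let $x\in S$ be the
diagonal norm with $|e_1|=|e_3|=t^{-1}$ and $|e_2|=t^2$. The torus $(\Gamma_N\cap U)\backslash Ux$,
with the $U$-invariant coefficient $y_2^a\in V^*$, is a $2$-cycle wh'se class does not depend on
$t$. Let $J$ be the corresponding linear form on $H^2(\Gamma_N,V_\C)$.

On $Ux$ we have $|y|\geqslant t^2$ unless $y_2=0$. For primitive $\xi$ we have $|\xi|\geqslant t$
unless $\xi=\pm e_2^*$. So for large $t$ only these two kinds of pairs occur in
$J(\Theta_Q(\varphi))$. Those with $y_2=0$ contribute nothing, since $a>0$. If $\xi=\pm e_2^*$,
then $S_{y,\xi}$ meets $Ux$ transversally in one point, with a sign that depends only on $\xi$. The
group $\Gamma_N\cap U$ translates $(y_1,y_3)$ by $(NQ\Z)^2$. Hence, for certain signs
$\epsilon_\pm$,
\[
J(\Theta_Q(\varphi))=Q^{a+2}\sum_\pm\epsilon_\pm\sum_{r,s\bmod N}
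\varphi\big((r,\pm Q,s),\pm e_2^*\big).
\]
For $\varphi=\varphi_\beta$, each inner sum has either only zero terms, or terms proportional to a
nontrivial character of $(r,s)$. So all the linear forms $J\circ\gamma^{-1}$, $\gamma\in\Gamma$,
vanish on $\mathcal V_H$. On the other hand, for a unimodular covector $\xi_0$ modulo $N$, the form
$J\circ\gamma^{-1}$ is nonzero on $\Theta_1(\mathbf 1_{\xi\equiv\xi_0})$ exactly when
$\xi_0\equiv\pm\gamma e_2^*$. Choosing one $\xi_0$ from each pair $\pm\xi_0$, we obtain $h_N$
classes which are independent modulo $\mathcal V_H$. Lemma \ref{lem-dim} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
The lower bound is \eqref{eq-reg-lower}. For the upper bound, by Hadamard's inequality and
\eqref{eq-betti}, it suffices to span $H^q(\CC_\Lambda\otimes\R)$ by integral classes of norm at
most $(n+1)^C$.

We have $H^0(\Lambda,V)=0$ by Zariski density, and $H^1(\Lambda,V)=0$ by \cite[\S 16]{bms}. In
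degree $3$ every cochain is a cocycle, and $\CC^3_\Lambda$ has a basis of bounded norm.

In degree $2$, choose $N$ as in \eqref{eq-level}. By Theorem \ref{thm-span} and Lemma
\ref{lem-size}, applied to characteristic functions of residue classes, $H^2(\Gamma_N,V)$ is
spanned by integral classes of norm at most $N^C$. The projection
$\Z[\Gamma/\Gamma_N]\to\Z[\Gamma/\Lambda]$ has norm at most $N^C$, and it splits equivariantly over
$\Q$. So it maps these classes to a spanning set of the required kind.
\end{proof}

\section{Analytic torsion along the deformation}\label{s-an}

It remains to prove Theorem \ref{thm-an}. As in \cite[\S 6]{pzz}, we cut the time integral at
a point tied to the length of the neck. The two parts are estimated in \S\ref{ss-st} and
\S\ref{ss-lt}.

Let $\Lambda=\Gamma_N$ and $R=\kappa\log N\gg1$. By \eqref{eq-disp}, we can fix $\kappa$ so small
that every nontrivial element of $\Gamma_N$ moves every point of $\{\rho\leqslant R\}$ by at least
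$R$. The closed manifolds $Z_{N,R}$ then have uniformly bounded geometry. Let $\theta_q(t)$ be the
heat trace on $q$-forms on $X_{N,R}$. We have
\begin{equation}\label{eq-split}
\mathcal M_\infty[\theta_q-b_q]=\mathcal M_R[\theta_q-b_q]
+\int_R^\infty\big(\theta_q(t)-b_q\big)\frac{dt}t .
\end{equation}

\subsection{Small time contribution}\label{ss-st}

\begin{prop}\label{prop-st}
We have $b_q\leqslant\theta_q(R)\leqslant Cne^{-cR}$, and
\[
\mathcal M_R[\theta_q-b_q]=n\vol(\Gamma\backslash S)\,\mathcal M_\infty[k_q]+O(ne^{-cR}).
\]
\end{prop}
\begin{proof}
Forms on $X_{N,R}$ with absolute boundary conditions correspond to $\iota$-invariant forms on
$Z_{N,R}$. So $\theta_q(t)$ is the integral over $X_{N,R}$ of the pointwise trace of the kernel of
$(1+\iota^*)e^{-t\Delta}$, where $\Delta$ acts on $Z_{N,R}$. Write $X_{N,R}=X'\cup X''$, where
$X'=\{\rho\leqslant R/2\}$ and $X''$ is the remaining neck. By Lemma \ref{lem-rho} and the uniform
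tubular neighborhoods, the three quantities
\[
n\vol(\Gamma\backslash S)-\vol X',\qquad\vol X'',\qquad\vol\partial X_{N,R}
\]
are $O(ne^{-cR})$.

Let $x\in X'$. Since $\rho$ is Lipschitz, the ball of radius $cR$ about $x$ is isometric to a ball
in $S$, together with $(F,h^F)$, and it does not contain $\iota x$. Finite propagation speed and
elliptic estimates (\cite{cgt}; see also \cite[\S 2]{ls}) show that the heat kernel at $(x,x)$
differs from that of $S$ by $O(e^{-cR^2/t})$. For the same reason, the kernel at $(\iota x,x)$ is
$O(e^{-cR^2/t})$. So, for $0<t\leqslant R$,
\[
\theta_q(t)=\vol(X')\,k_q(t)+O(ne^{-cR^2/t})+\theta''(t),
\]
where $\theta''$ is the integral over $X''$.

By bounded geometry, the heat kernel is uniformly bounded for $t\geqslant1$. So
$\theta''(t)=O(ne^{-cR})$ for these $t$. For $t\leqslant1$, the local expansions along the diagonal
and along the fixed hypersurface of $\iota$ are uniform. They give
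\[
\theta''(t)=\sum_{j=0}^5\alpha_jt^{-j/2}+O(ne^{-cR}t^{1/2}),\qquad\alpha_j=O(ne^{-cR}).
\]
Hence $\mathcal M_R[\theta'']=O(ne^{-cR}\log R)$.

By \eqref{eq-gap}, we have $k_q(t)\leqslant Ce^{-\lambda_0t}$ for $t\geqslant1$. This proves the
bound on $\theta_q(R)$, and it shows that
$\mathcal M_R[k_q]=\mathcal M_\infty[k_q]+O(e^{-cR})$. Finally,
$\int_0^Re^{-cR^2/t}\,dt/t=O(e^{-cR})$ and $\mathcal M_R[b_q]=O(b_q\log R)$. Adding these estimates
gives the second assertion.
\end{proof}

\subsection{Large time contribution}\label{ss-lt}

\begin{prop}\label{prop-lt}
We have $0\leqslant\int_R^\infty(\theta_q(t)-b_q)\,dt/t\leqslant Cne^{-cR}$.
\end{prop}
\begin{proof}
Let $d$ be the de Rham operator on $L^2$-forms on $X_{N,R}$, with domain $\mathcal A_{N,R}$.
Proposition \ref{prop-derham} provides chain maps
$\mathcal I:\mathcal A_{N,R}\to\CC_\Lambda\otimes\C$ and
$\mathcal W:\CC_\Lambda\otimes\C\to\mathcal A_{N,R}$, and a homotopy $h$ with
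$1-\mathcal W\mathcal I=dh+hd$. An exact form $\alpha$ has the primitive
$\mathcal Wd_\Lambda^{-1}\mathcal I\alpha+h\alpha$. So Lemma \ref{lem-compare} applies to $d$ and
$d_\Lambda$ with $A=e^{CR}$. Put $\e=e^{-R}/(2A^2)$. By \eqref{eq-small}, and since
$n\geqslant N=e^{R/\kappa}$,
\[
\EE(d,\e)\leqslant\EE(d_\Lambda,e^{-R})\leqslant Cne^{-cR}.
\]
The nonzero eigenvalues of $\Delta_q$ are the squares of the nonzero singular values $\sigma$ of
$d^{q-1}$ and $d^q$. For each of them,
\[
\int_R^\infty e^{-t\sigma^2}\frac{dt}t\leqslant e^{-R\sigma^2}\log(1+\sigma^{-2})
\leqslant e^{-R\sigma^2}\log(2\e^{-2})+2\log^+(\e/\sigma).
\]
The sum over $\sigma$ is at most $CR\,\theta_q(R)+2\EE(d,\e)$. We conclude with Proposition
\ref{prop-st}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-an}]
Insert Propositions \ref{prop-st} and \ref{prop-lt} into \eqref{eq-split}, multiply by
$(-1)^qq/2$, and sum over $q$. By \eqref{eq-l2}, this gives
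$\mathscr T(X_{N,R})=n\tau_V+O(ne^{-cR})$, and $e^{-cR}=N^{-c\kappa}$.
\end{proof}

\end{document}
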